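\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Pm}{\mathcal P_m}
\newcommand{\ms}{\mathsf m}
\newcommand{\is}{\mathsf i}
\newcommand{\HH}{\mathsf H}
\newcommand{\Id}{{\rm Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\begin{flushleft}{\bf\underline{#1}}\end{flushleft}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The Landau-Coulomb equation with large critical data]{Regularization estimates and global well-posedness for the Landau-Coulomb equation with large data in the critical Morrey space}
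\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially homogeneous Landau-Coulomb equation for initial data that give mass at most $Kr\brak{x}^{-3}$ to each small ball $B_r(x)$. Up to the weight, this is the largest class of non-negative data with the scaling of $L^{3/2}$. It contains weak $L^{3/2}$ as well as measures carried by curves and surfaces. For arbitrarily large $K$, and data with more than $9/2$ moments that are not carried by a line, we prove global existence, uniqueness, weak stability and the bound $\norm{f(t)}_{L^\infty}\le C/t$. Uniqueness holds among solutions with bounded moments that are bounded at positive times, with no rate prescribed as $t\to0$.

Below the critical exponent, we obtain existence for measure data and uniqueness for generic data in every $L^p$, $p\ge1$. We also show that for $p<3/2$ the rate $1/t$ fails, even near equilibrium.
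\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Landau-Coulomb equation describes how collisions redistribute the velocities of charged particles. In the spatially homogeneous setting, the density $f(t,v)\ge0$ solves
\begin{equation}\label{eq:landau}
\partial_tf=\Q(f,f):=\nabla\cdot\big(A[f]\nabla f-f\nabla a[f]\big)\qquad\text{in }(0,\infty)\times\R^3,
\end{equation}
where
\[
A[f]=\frac{\Pi(v)}{8\pi|v|}*f,\qquad a[f]=\frac1{4\pi|v|}*f,\qquad \Pi(z)=\Id-\frac{z\otimes z}{|z|^2}.
\]
Equivalently, $\partial_tf=A[f]:\nabla^2f+f^2$. Since $A[f]$ is locally bounded below, \eqref{eq:landau} is often compared with $\partial_tu=\Delta u+u^2$. Accordingly, we call a norm \emph{critical} if it is invariant under translations and under $g\mapsto\lambda^2g(\lambda\,\cdot)$. The critical Lebesgue space is $L^{3/2}$.

Global weak solutions go back to Villani \cite{Villani}. In \cite[Theorem 1.1]{GGL1}, Golding, Gualdani and Loher constructed unique global classical solutions for data that have many moments and are close to a Maxwellian in $L^p$, $p>3/2$. They conjectured that $p$ could be taken arbitrarily close to $1$. Guillen and Silvestre \cite{GS} then proved that the Fisher information decreases, which excludes blow-up. Global smooth solutions are now known for large data in weighted $L^p$, $p\ge3/2$ \cite{GL,GGL2}, and for data with finite entropy and five moments \cite{Ji}; see also \cite{DGGL}. Very recently, Xu \cite{Xu} bounded smooth solutions at positive times in terms of mass, energy and entropy alone.

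Much less is known about uniqueness, because solutions that are smooth for $t>0$ could still branch at $t=0$. Fournier's theorem \cite{Fournier} rules this out when $\norm{f(t)}_{L^\infty}$ is integrable in time, which covers $p>3/2$. Two results reach the critical scaling. He, Ji and Luo \cite{HJL} proved uniqueness for data in a logarithmically strengthened, weighted $H^{-1/2}$ space. Gualdani and Sun \cite{GSun} proved uniqueness of weak solutions with $\brak v^5f\in C([0,T];L^{3/2})$ and a corresponding gradient bound. Both proofs rely on a decomposition into a regular part and a part that is small in the critical norm.

\medskip

In this paper we treat critical data for which no such decomposition exists. The semilinear model offers no guidance here: for large $K$, the equation $\partial_tu=\Delta u+u^2$ has no non-negative local solution with datum $K|v|^{-2}\mathbf 1_{B_1}$ \cite{BP}. For the same datum, however, $a[f]\approx K\log(1/|v|)$ near the origin. A critical concentration that persists over many scales therefore strengthens the diffusion until the reaction is negligible. Our proof turns this observation into an estimate.

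We first fix notation. Set $\brak v=(1+|v|^2)^{1/2}$ and $\nu(v)=\brak v^{-3}$. Densities are identified with measures, balls are open, and $\norm g_{L^1_m}=\int\brak v^m\dd|g|$. Throughout, $m>9/2$ is fixed. We let $\Pm$ be the set of probability measures $g$ on $\R^3$ with $\norm g_{L^1_m}<\infty$ that are not carried by a straight line. The last condition is quantified by
\[
\delta(g):=\inf_{\text{lines }\mathsf l}\int\dist(w,\mathsf l)^2\,\nu(w)\dd g(w).
\]
By a \emph{solution} with datum $f_{in}\in\Pm$ we mean a function $f\ge0$ such that:
\begin{itemize}
\item $f$ is a classical solution of \eqref{eq:landau} on $(0,\infty)\times\R^3$;
\item $f\in L^\infty(0,T;L^1_m)\cap L^\infty(s,T;L^\infty)$ whenever $0<s<T<\infty$;
\item $f(t)\rightharpoonup f_{in}$ weakly as measures when $t\to0^+$.
\end{itemize}
Nothing is assumed about the growth of $\norm{f(t)}_{L^\infty}$ as $t\to0^+$. Our main result is the following.

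\begin{theorem}\label{thm:main}
Let $m>9/2$ and $f_{in}\in\Pm$. Suppose that for some $K<\infty$,
\begin{equation}\label{eq:morrey}
f_{in}(B_r(x))\le Kr\brak x^{-3}\qquad\text{for all }x\in\R^3,\ 0<r\le1.
\end{equation}
Then \eqref{eq:landau} has exactly one solution $f$ with datum $f_{in}$. For every $T<\infty$ it satisfies
\begin{equation}\label{eq:rate}
\norm{f(t)}_{L^\infty}\le\frac Ct\qquad\text{for }0<t\le T,
\end{equation}
where $C$ depends only on $m$, $K$, $T$, an upper bound for $\norm{f_{in}}_{L^1_m}$ and a lower bound for $\delta(f_{in})$.

Moreover, let $f^n$ be any solutions whose data $f^n_{in}\in\Pm$ are bounded in $L^1_m$ and converge weakly to $f_{in}$. Then $f^n(t)\to f(t)$ in $L^1$ for every $t>0$. The data $f^n_{in}$ need not satisfy \eqref{eq:morrey}.
\end{theorem}

Condition \eqref{eq:morrey} is the weakest critical condition on $\brak v^3f_{in}$. Indeed, if $\brak v^3f_{in}$ belongs to any critical normed space continuously embedded in the distributions, then pairing its rescaled translates with a fixed bump function gives \eqref{eq:morrey}. Thus, under the moment assumption, Theorem \ref{thm:main} covers $\brak v^3f_{in}\in L^{3/2}$, $H^{-1/2}$ or $L^{3/2,\infty}$, with norm of any size. By H\"older's inequality it covers all densities in $L^p\cap L^1_m$ with $p>3/2$ and $m>\frac92\frac{p-1}{p-3/2}$, in particular the data of \cite[Theorem 1.1]{GGL1}. (For such data, finer short-time rates are proved in \cite{GL,GGL2}.) The theorem also applies to singular measures, such as the uniform measure on a sphere or on a circle.

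The stability statement carries uniqueness past the critical scaling.

\begin{corollary}\label{cor:super}
Let $m>9/2$.
\begin{itemize}
\item[(a)] For every $1\le p<\infty$, the data with exactly one solution contain a dense $G_\delta$ subset of the probability densities in $L^1_m\cap L^p$.
\item[(b)] There is a function $\kappa$, depending only on $m$, with $\kappa(r)\to\infty$ as $r\to0$, such that existence and uniqueness still hold when $Kr$ is replaced by $Kr\kappa(r)$ in \eqref{eq:morrey}.
\end{itemize}
\end{corollary}

Existence itself requires neither \eqref{eq:morrey} nor finite entropy.

\begin{proposition}\label{prop:exist}
Every $f_{in}\in\Pm$ admits a solution. If $\norm{f_{in}}_{L^1_m}\le M$ and $\delta(f_{in})\ge\delta_0$, then every solution satisfies $\norm{f(t)}_{L^\infty}\le C(m,M,\delta_0,T)\,t^{-2}$ for $0<t\le T$.
\end{proposition}

On the other hand, \eqref{eq:rate} does not extend to any $L^p$ with $p<3/2$. Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

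\begin{proposition}\label{prop:sharp}
Let $1<p<3/2$ and $1\le q<\frac3{2p}$. There are Schwartz class solutions $f^n$ and times $t_n\to0$ such that $f^n(0)\to\mu$ in $L^p\cap L^1_k$ for every $k$, while $t_n^q\norm{f^n(t_n)}_{L^\infty}\to\infty$.
\end{proposition}

In particular, the rate $1/t$ conjectured in \cite{GGL2} cannot hold with a constant depending only on mass, energy and entropy. As for the conjecture of \cite{GGL1}, for $p<3/2$ we obtain existence always and uniqueness generically, while a uniform time-integrable smoothing rate is impossible. We do not prove uniqueness for \emph{every} $L^p$ datum with $p<3/2$. Nor do we treat weak solutions that are not known to be bounded at positive times.

The proof of Theorem \ref{thm:main} has three parts. The first is a Fisher information estimate localized at an arbitrarily small scale, which gives \eqref{eq:rate} for every solution. It rests on the lifting and the spherical inequality of \cite{GS}, and it closes through a Riccati inequality as in \cite{Ji}. The closest earlier argument is that of Xu \cite{Xu} for the weight $\brak v^{-1}$. The identity \eqref{eq:identity}, the comparison with a collision-invariant weight and the use of Hardy's inequality for close pairs all appear there. What is new here is that the estimate is uniform in the scale although $A[f]$ is unbounded. This comes from a maximum principle in the center of the localizing weight. The resulting statement is in the spirit of the local smoothing of Jia and \v Sver\'ak \cite{JS} for the Navier-Stokes equations.

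The second part shows that $tf(t,x)$ is small unless $f_{in}$ has a critical amount of mass at scale $\sqrt t$ near $x$, while its potential at that scale is bounded. Near a given point this can happen only at boundedly many dyadic scales. That singularities of $f$ strengthen the diffusion was exploited earlier, by other means, in \cite{GG,CGG}.

The third part estimates the difference of two solutions in a weighted $\dot H^{-2}$ norm. Working at this level of regularity is an idea of Gualdani and Sun \cite{GSun}. With \eqref{eq:rate} alone, Gr\"onwall's lemma loses a large power of $t$. We build a time-dependent Muckenhoupt weight that absorbs the growth on the sets found in the second part, and we show that it costs only a small power of $t$.

Section \ref{sec:prelim} gathers the tools we quote. Sections \ref{sec:morrey} and \ref{sec:Linfty} contain the a priori estimates, and Section \ref{sec:exist} extends them to all solutions. Section \ref{sec:location} locates the concentrations. Theorem \ref{thm:main} and Corollary \ref{cor:super} are proved in Section \ref{sec:unique}, and Proposition \ref{prop:sharp} in Section \ref{sec:sharp}. A counting lemma is deferred to the Appendix.

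\section{Preliminaries}\label{sec:prelim}

\subsection{Known results}
A solution in $C^1([0,\infty);\mathcal S(\R^3))$ is called a \emph{Schwartz solution}. Such solutions conserve mass, momentum and energy. They satisfy the $H$-theorem: the entropy $\int f\log f$ decreases, with dissipation
\[
D(f)=\frac12\iint\frac{f(v)f(w)}{8\pi|v-w|}\big|\Pi(v-w)\big(\nabla\log f(v)-\nabla\log f(w)\big)\big|^2\dd v\dd w.
\]
The next statement combines the global theorem of \cite{GS} with the local theory of \cite{HST}.

\begin{theorem}[{\cite[Theorem 1.2]{GS}, \cite[Theorem 1.1]{HST}}]\label{thm:GS}
Any probability density that lies in $C_c^\infty$, or is a finite sum of Gaussians, is the datum of a Schwartz solution. This solution is positive for $t>0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{Fournier}}]\label{thm:Fournier}
Two distributional solutions of \eqref{eq:landau} in $L^\infty(0,T;L^1_2)\cap L^1(0,T;L^\infty)$ with the same datum coincide.
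\end{theorem}

\begin{lemma}[{\cite[Lemma 8]{CDH}}]\label{lem:moments}
A Schwartz solution satisfies $\norm{f(t)}_{L^1_m}\le C(1+t)$, where $C$ depends only on $m$ and on upper bounds for the $L^1_m$ norm and the entropy of $f(0)$.
\end{lemma}

\begin{lemma}[{\cite{GS}; see also \cite[Section 2]{Ji}}]\label{lem:sphere}
Let $\Omega_j=(e_j\times y)\cdot\nabla_y$. If $F$ is smooth, positive and even on the unit sphere of $\R^3$, then
\[
\sum_{i,j}\int_{S^2}F\,|\Omega_i\Omega_j\log F|^2\ge\frac{19}4\sum_j\int_{S^2}F\,|\Omega_j\log F|^2.
\]
\end{lemma}

We write $\M$ for the centered maximal function and $R=(R_{ij})$, where $R_{ij}=\partial_i\partial_j(-\Delta)^{-1}$. The $A_1$ constant $[\omega]$ of a weight is the least $C$ with $\M\omega\le C\omega$. For example, $[\brak\cdot^{-2}]<\infty$. A bound $[\omega]\le C$ is preserved by translations, dilations, positive linear combinations and weighted geometric means. An $A_1$ weight, or a quotient of two $A_1$ weights, is an $A_2$ weight with controlled constant.

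\begin{lemma}[\cite{CF,CR}]\label{lem:weights}
If $\omega$ is an $A_2$ weight, then $R$ is bounded on $L^2(\omega\dd v)$, with norm controlled by the $A_2$ constant. If $0\ne g\in L^\infty$, then $[(\M g)^{1/2}]$ is bounded by a universal constant.
\end{lemma}

\subsection{The coefficients}
Set $b[g]=|\cdot|^{-2}*g$. Since $A[g]=\frac1{8\pi}\nabla^2(|\cdot|*g)$, the tensor $\partial_kA_{ij}$ is fully symmetric, $\tr A=a$ and $\nabla\cdot A=\nabla a$. For a probability measure $g$, the definitions and the inequality $|v-w|\le\brak v\brak w$ give
\begin{equation}\label{eq:coef}
0\le A\le\frac a2\Id,\qquad|\nabla A|\le Cb,\qquad\frac1{4\pi\norm g_{L^1_m}\brak v}\le a\le\sqrt b.
\end{equation}

\begin{lemma}\label{lem:delta}
Let $g$ be a probability measure with $\norm g_{L^1_m}\le M$.
\begin{itemize}
\item[(a)] $A[g]\ge\frac1{8\pi}\delta(g)\,\nu\,\Id$.
\item[(b)] $\delta(g)$ is a continuous function of the numbers $\int\nu\dd g\in[1/M,1]$, $\int w_i\nu\dd g$ and $\int w_iw_j\nu\dd g$. It vanishes only if $g$ is carried by a line.
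\item[(c)] If $g$ is a density and $\int g\log g\le H$, then $\delta(g)\ge c(M,H)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For a unit vector $e$, we have $8\pi A[g](v)e\cdot e=\int\dist(w,v+\R e)^2|v-w|^{-3}\dd g(w)$. This gives (a). For (b), note that $\delta(g)$ is the sum of the two smallest eigenvalues of $\int(w-\bar w)^{\otimes2}\nu\dd g$, where $\bar w$ is the barycenter of $\nu g$. For (c), choose $\varrho=\varrho(M)$ with $g(B_\varrho)\ge3/4$. Since $\int g\log_+g\le C(M,H)$, there is $r=r(M,H)>0$ such that any tube of radius $r$ carries mass at most $1/4$ inside $B_\varrho$. Hence $\delta(g)\ge r^2\brak\varrho^{-3}/2$.
\end{proof}

For $t>0$, and for $\varphi$ with bounded first and second derivatives, any solution satisfies
\begin{equation}\label{eq:weak}
\frac{\dd}{\dd t}\int f\varphi=\int f\big(A:\nabla^2\varphi+2\nabla a\cdot\nabla\varphi\big).
\end{equation}
By symmetrization, the last term equals $-\frac1{4\pi}\iint f(v)f(w)\frac{v-w}{|v-w|^3}\cdot(\nabla\varphi(v)-\nabla\varphi(w))$. Consequently,
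\begin{equation}\label{eq:weak2}
\Big|\frac{\dd}{\dd t}\int f\varphi\Big|\le C\norm{\nabla^2\varphi}_{L^\infty}\int_{\operatorname{supp}\varphi}af,\qquad
\norm{f(t)}_{L^1_m}\le\norm{f_{in}}_{L^1_m}+C\int_0^t\norm a_{L^\infty}\norm f_{L^1_m}\dd s.
\end{equation}
For the second bound, take for $\varphi$ compactly supported truncations of $\brak v^m$ with $|\nabla^2\varphi|\le C\brak v^{m-2}$.

\section{Local-in-Time Propagation of Morrey Norms}\label{sec:morrey}

In this section we show that a critical bound on the mass at all scales above $L$ survives for a time comparable to $L^2$, whatever happens below that scale. For dyadic $L\in\{1,\frac12,\frac14,\dots\}$, define
\[
\ell(v)=\ell_L(v)=L\sqrt{\nu(v)},\qquad\chi_x(v)=\frac{\ell(v)}{(\ell(v)^2+|v-x|^2)^2},\qquad\ms_L(g)=L^2\sup_x\int\chi_x\dd g.
\]
The function $\ell$ is $1$-Lipschitz, its values at points within distance $2$ are comparable, and $\nu/\ell^2=L^{-2}$.

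Since $\chi_x\le\ell^{-3}=L^{-3}\brak v^{9/2}$, we have $\ms_L(g)\le L^{-1}\norm g_{L^1_m}$. The family $\{\chi_x\}$ is also locally equicontinuous. As $m>9/2$, it follows that $\ms_L$ is continuous along weakly convergent sequences that are bounded in $L^1_m$. Finally, summing over dyadic shells in $B_1(x)$ and using $\chi_x\le1$ outside, we see that
\begin{equation}\label{eq:mL0}
\eqref{eq:morrey}\quad\text{implies}\quad\ms_L(f_{in})\le C(K+1)\ \text{ for all }L.
\end{equation}

\begin{proposition}\label{prop:morrey}
Let $f$ be a Schwartz solution with $\norm{f(0)}_{L^1_m}\le M$, $\delta(f(0))\ge\delta_0$ and $\ms_L(f(0))\le K$ for all dyadic $L\in[L_0,1]$. There are $\eps\in(0,1)$ and $C$, depending only on $m,M,\delta_0,K$, such that for all such $L$ and $0<t\le\eps L^2$,
\begin{equation}\label{eq:boot}
\norm{f(t)}_{L^1_m}\le2M,\qquad\delta(f(t))\ge\delta_0/2,\qquad\ms_{L'}(f(t))\le2K\quad\text{for dyadic }L'\in[L,1],
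\end{equation}
and
\begin{equation}\label{eq:b}
b[f(t)]\le C\sqrt\nu\,L/t.
\end{equation}
\end{proposition}

The proof is a continuity argument based on the following lemma.

\begin{lemma}\label{lem:fisher}
In this setting, suppose that \eqref{eq:boot} holds on $[0,t^*]$ for some $t^*\le L^2$. Then on $(0,t^*]$ we have \eqref{eq:b} and $\ms_L(f(t))\le K\exp(C\sqrt t/L)$, with $C=C(m,M,\delta_0,K)$.
\end{lemma}

\begin{proof}
We use a parameter $\theta\in(0,\frac12)$, which is fixed in Step 4. Constants depend on $\theta$ only when they are written $C_\theta$.

\step{Step 1: Splitting the collision operator}

We first note that
\begin{equation}\label{eq:balls}
f(t,B_r(v))\le C\nu(v)\,r\qquad\text{for }\ell_L(v)\le r\le1.
\end{equation}
For $r\le\ell_1(v)$ this follows from the bounds on $\ms_{L'}$. For larger $r$, it follows from $f(t,B_1(v))\le C\brak v^{-9/2}=C\nu(v)\ell_1(v)$.

Let $\zeta$ be smooth and non-increasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
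\[
z=v-w,\qquad\rho=\theta\,\ell\Big(\frac{v+w}2\Big),\qquad k^\flat=\zeta^2\Big(\frac{|z|}\rho\Big)\frac{\Pi(z)}{8\pi|z|},\qquad k^\sharp=\frac{\Pi(z)}{8\pi|z|}-k^\flat.
\]
On the support of $k^\flat$ we have $|z|\le2\theta\ell(v)$, and on that of $k^\sharp$ we have $|z|\ge c\theta\ell(v)$. With $F=f(v)f(w)$, we split $\Q(f,f)=\Q^\flat+\mathcal Lf$, where
\begin{gather*}
\Q^\flat=\int(\nabla_v-\nabla_w)\cdot k^\flat(\nabla_v-\nabla_w)F\dd w,\qquad\mathcal Lg=\nabla\cdot(A^\sharp\nabla g-d^\sharp g),\\
A^\sharp=\int k^\sharp f(w)\dd w,\qquad d^\sharp=-\int(\nabla_w\cdot k^\sharp)f(w)\dd w.
\end{gather*}
Both kernels satisfy $|\nabla^jk|\le C|z|^{-1-j}$. We sum \eqref{eq:balls} over dyadic shells and use $\int_{|z|\ge1}|z|^{-j}f(w)\dd w\le C\brak v^{-j}$ for $j=1,2$. This gives, for $\theta^2\le\delta_0/4$,
\begin{equation}\label{eq:far}
c\nu\,\Id\le A^\sharp\le C_\theta\big(\brak v^{-1}+\nu/\ell\big)\Id,\qquad|\nabla^jA^\sharp|+|\nabla^{j-1}d^\sharp|\le C_\theta\nu\ell^{-j}\quad(j=1,2,3).
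\end{equation}
The lower bound is that of Lemma \ref{lem:delta}(a): discarding $|z|\le\theta$ lowers $\int\dist(w,v+\R e)^2\nu f$ by at most $\theta^2$.

Let $\phi$ be either $\chi_x$ or $\ell^2\chi_x$. Then $\phi=\Phi(v-x,v)$, where $|\nabla_1^i\nabla_2^j\Phi|\le C\Phi\,d^{-i}\brak v^{-j}$ and $d=\ell(v)+|v-x|$. In particular $|\nabla_v^j\phi|\le C\phi\,\ell^{-j}$. We claim that the adjoint of $\mathcal L$ satisfies
\begin{equation}\label{eq:freeze}
\mathcal L^*\phi=A^\sharp(v):\nabla_v^2\phi+(\nabla\cdot A^\sharp+d^\sharp)\cdot\nabla_v\phi\le A^\sharp(x):\nabla_x^2\phi+C_\theta L^{-2}\phi.
\end{equation}
Indeed, the drift term is at most $C_\theta\nu\ell^{-2}\phi$. Next,
\[
|A^\sharp(v):(\nabla_v^2-\nabla_x^2)\phi|\le C_\theta\big(\brak v^{-1}+\nu/\ell\big)\frac\phi{\brak v\ell}\le C_\theta L^{-2}\phi.
\]
Finally, $|\nabla A^\sharp|\le C_\theta L^{-2}\ell\le C_\theta L^{-2}d$ on the segment $[x,v]$. So $|A^\sharp(v)-A^\sharp(x)|\,|\nabla_x^2\phi|\le C_\theta L^{-2}\phi$, and \eqref{eq:freeze} follows.

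\step{Step 2: Local Fisher information (Distant Collisions)}

Steps 2 and 3 are inequalities at a fixed time. In them we assume that $f>0$ and that all derivatives of $\log f$ of positive order are bounded. This assumption is removed in Step 4. Let $\phi=\ell^2\chi_x$ and
\[
\xi=\nabla\log f,\quad S=\nabla^2\log f,\quad e=f|\xi|^2,\quad I(x)=L^2\int\phi e,\quad\is=\sup_xI(x),\quad J(x)=\int\phi\nu f|\xi|^4.
\]
The derivative of $\int\phi e$ in a direction $g$ is $\mathcal V(g)=\int\phi(2\xi\cdot\nabla g-|\xi|^2g)$. Write $\mathcal L=A^\sharp:\nabla^2+d_1\cdot\nabla+d_0$, with $d_1=\nabla\cdot A^\sharp-d^\sharp$ and $d_0=-\nabla\cdot d^\sharp$. A direct computation gives
\[
2\xi\cdot\nabla\mathcal Lf-|\xi|^2\mathcal Lf=\mathcal Le-2f\tr(SA^\sharp S)+2f\xi_k\big[\partial_kA^\sharp:(S+\xi\otimes\xi)+\partial_kd_1\cdot\xi+\partial_kd_0\big].
\]
By \eqref{eq:far}, the second term is at most $-c\nu f|S|^2$. By Young's inequality, for any $\eta>0$ the sum of the last term and $C_\theta L^{-2}e$ is at most $\eta\nu f(|S|^2+|\xi|^4)+C_{\theta,\eta}\nu f\ell^{-4}$. We also have $\int\phi\nu f\ell^{-4}=L^{-2}\int\chi_xf\le CL^{-4}$. Integrating by parts,
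\[
J=-\int f\,\nabla\cdot(\phi\nu|\xi|^2\xi)\le C\int\phi\nu f\big(|\xi|^2|S|+|\xi|^3/\ell\big),\qquad\text{so}\qquad J\le C\int\phi\nu f|S|^2+CL^{-4}.
\]
We take $\eta$ small and apply \eqref{eq:freeze} to $\int\phi\,\mathcal Le$. The result is
\begin{equation}\label{eq:Vfar}
\mathcal V(\mathcal Lf)\le L^{-2}A^\sharp(x):\nabla^2I(x)-c_1J+C_\theta L^{-4},
\end{equation}
with $c_1>0$ independent of $\theta$.

\step{Step 3: Local Fisher information (Close Collisions)}

On $\R^6$ we use the orthonormal coordinates $(v+w)/\sqrt2$ and $y=z/\sqrt2$. Let
\[
B_j=(e_j\times z)\cdot(\nabla_v-\nabla_w)=2\Omega_j,\qquad\sigma=(8\pi|z|^3)^{-1/2}\zeta(|z|/\rho),\qquad X_j=\sigma B_j.
\]
The fields $X_j$ are divergence free and tangent to the spheres on which $v+w$ and $|y|$ are constant. Moreover $\Q^\flat=\sum_j\int X_j^2F\dd w$.

Put $G=\log F$ and $P_j=X_jG$. For a symmetric $6\times6$ matrix field $\HH$, let $\mathcal I_j(\HH)$ be the derivative of $\iint F\,\HH(\nabla G,\nabla G)$ in the direction $X_j^2F$. Since $\nabla G=(\xi(v),\xi(w))$, symmetry in $v$ and $w$ gives
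\[
2\mathcal V(\Q^\flat)=\sum_j\mathcal I_j(\HH)\qquad\text{for }\HH=\operatorname{diag}\big(\phi(v)\Id,\phi(w)\Id\big).
\]
We drop the index $j$ for a moment. For any $\HH$, the matrix $\dot\HH=X\HH-(DX)\HH-\HH(DX)^T$ satisfies
\[
\dot\HH(\nabla G_1,\nabla G_2)=X\big(\HH(\nabla G_1,\nabla G_2)\big)-\HH(\nabla XG_1,\nabla G_2)-\HH(\nabla G_1,\nabla XG_2).
\]
As $X^2F=F(XP+P^2)$, we have
\[
\mathcal I(\HH)=\iint2F\,\HH(\nabla G,\nabla XP)+4FP\,\HH(\nabla G,\nabla P)+X^2F\,\HH(\nabla G,\nabla G).
\]
We integrate by parts along $X$ in the first and third terms. The terms in $FP\,\HH(\nabla G,\nabla P)$ cancel, and we obtain
\begin{equation}\label{eq:identity}
\mathcal I(\HH)=-\iint F\big[2\HH(\nabla P,\nabla P)+2\dot\HH(\nabla G,\nabla P)+P\,\dot\HH(\nabla G,\nabla G)\big].
\end{equation}
These integrations take place on spheres, so no boundary term arises at $z=0$. All integrands are $O(|z|^{-2})$ there, because $BG=O(|z|^2)$.

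Let $\bar\phi=\phi(\frac{v+w}2)$ and split $\HH=\HH_0+\HH_1$ with $\HH_0=\bar\phi\,\Id$. The field $B$ generates isometries that preserve $\sigma$ and $\bar\phi$. Hence $Y=\nabla\sigma\cdot\nabla$ commutes with $B$, and
\[
\dot\HH_0(\nabla G_1,\nabla G_2)=-\bar\phi\,(BG_1\,YG_2+BG_2\,YG_1).
\]
With $p=BG$, so that $P=\sigma p$, the last two terms of \eqref{eq:identity} for $\HH_0$ therefore add up to
\[
2\iint\bar\phi\,\big[Fp\,YP+B(FP)\,YG\big]=2\iint\bar\phi F\,[p\,YP-P\,Yp]=2\iint\bar\phi F|\nabla\sigma|^2p^2.
\]
Define $\mathcal D=\sum_j\iint\bar\phi F|\nabla P_j|^2$ and $\mathcal R=\sum_j\iint\bar\phi FP_j^2/|y|^2$. The function $F$ is even in $y$, and $|\nabla P_j|^2\ge|y|^{-2}\sum_i|\Omega_iP_j|^2$. So Lemma \ref{lem:sphere}, applied on each sphere, gives $\mathcal R\le\frac4{19}\mathcal D$. Also $|\nabla\sigma|\le\frac32\sigma/|y|+C\rho^{-5/2}$, whence $|\nabla\sigma|^2\le3\sigma^2/|y|^2+C\rho^{-5}$. Since $-2\mathcal D+6\mathcal R\le-\mathcal D/2$,
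\[
\sum_j\mathcal I_j(\HH_0)\le-\frac12\mathcal D+C\iint_{|z|\le\rho}\bar\phi F\rho^{-3}|\nabla G|^2.
\]
On $\{|z|\le\rho\}$ the values of $\phi$ at $v$, $w$ and the midpoint are comparable, and so are those of $\ell$. There $|\HH_1|\le C\bar\phi|z|/\ell\le C\theta\bar\phi$ and $|\dot\HH_1|\le C\bar\phi|z|^{-1/2}/\ell$. By \eqref{eq:identity}, Young's inequality and $\mathcal R\le\mathcal D$,
\[
\sum_j\mathcal I_j(\HH_1)\le\Big(\frac14+C\theta\Big)\mathcal D+C\iint_{|z|\le\rho}\bar\phi F\ell^{-2}\big(|z|^{-1}|\nabla G|^2+|z||\nabla G|^4\big).
\]
For small $\theta$, the terms in $\mathcal D$ have a negative sum. Let $a^\flat(v)=\int_{|z|\le\ell(v)}f(w)|z|^{-1}\dd w$. By symmetry and \eqref{eq:balls},
\[
\mathcal V(\Q^\flat)\le C\theta J+C_\theta\int\phi e\,\big(L^{-2}+a^\flat/\ell^2\big).
\]
Hardy's inequality for $\sqrt f$ on the ball $B_{\ell(v)}(v)$ gives
\[
\int_{B_{\ell(v)}(v)}\frac{f(w)}{|z|^2}\dd w\le C\int_{B_{\ell(v)}(v)}\big(e+f/\ell^2\big)\le C\frac\nu\ell(1+\is).
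\]
Outside this ball we argue as for \eqref{eq:far}. With the Cauchy-Schwarz inequality, we get
\begin{equation}\label{eq:hardy}
b[f]\le C\frac{\sqrt\nu}L(1+\is),\qquad a^\flat\le C\big(\nu\ell\,b[f]\big)^{1/2}\le C\nu(1+\is)^{1/2}.
\end{equation}
Therefore
\begin{equation}\label{eq:Vnear}
\mathcal V(\Q^\flat)\le C\theta J+C_\theta L^{-4}(1+\is)^{3/2}.
\end{equation}

\step{Step 4: Maximum principle}

We fix $\theta$ so small that $C\theta\le c_1/2$ in \eqref{eq:Vnear}. By the Cauchy-Schwarz inequality,
\[
J=L^{-2}\int\chi_x\ell^4f|\xi|^4\ge L^{-2}\Big(\int\phi e\Big)^2\Big/\int\chi_xf\ge cL^{-4}I^2.
\]
Adding \eqref{eq:Vfar} and \eqref{eq:Vnear} thus yields
\begin{equation}\label{eq:riccati}
\partial_tI\le A^\sharp(x):\nabla^2I+L^{-2}\big(-cI^2+C(1+\is)^{3/2}\big).
\end{equation}

To remove the assumption on $\log f$, we run the argument for $\tilde f=f+g$, where $g=\varsigma e^{\Gamma t}\brak v^{-m-4}$ and $\varsigma e^\Gamma\le1$. The function $\log\tilde f$ has bounded derivatives. For small $\varsigma$, $\tilde f$ satisfies \eqref{eq:boot} with $3M$ and $3K$ in place of $2M$ and $2K$. Since $f$ is a Schwartz solution, $\mathcal E=\partial_t\tilde f-\Q(\tilde f,\tilde f)$ satisfies $|\mathcal E-\Gamma g|+|\nabla(\mathcal E-\Gamma g)|\le C_fg$. Choose $\Gamma=C_f+1$, so that $\mathcal E\ge g$. The extra term in $\partial_tI$ is then
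\[
L^2\mathcal V(\mathcal E)\le L^2\int\phi\,|\nabla\mathcal E|^2/\mathcal E\le C_f'\varsigma.
\]
So for small $\varsigma$, \eqref{eq:riccati} holds for the quantities built from $\tilde f$.

The function $I$ is bounded and tends to $0$ as $|x|\to\infty$, uniformly on $[0,t^*]$. Suppose it touches $C_2L^2/t$ for the first time at $(t,x)$. At that point $I=\is\ge C_2$, $\nabla^2I\le0$ and $\partial_tI\ge-L^{-2}\is^2/C_2$. For large $C_2$ this contradicts \eqref{eq:riccati}. Hence $\is\le C_2L^2/t$. As $f\le\tilde f$, \eqref{eq:hardy} gives \eqref{eq:b} and $a^\flat\le C\nu L/\sqrt t$.

\step{Step 5: Local mass}

We return to $f$. Integrating by parts twice and symmetrizing,
\[
\int\chi_x\Q^\flat=\frac12\iint F\,(\nabla_v-\nabla_w)\cdot k^\flat\big(\nabla\chi_x(v)-\nabla\chi_x(w)\big)\le C\int\chi_xf\,\frac{a^\flat}{\ell^2}.
\]
By \eqref{eq:freeze}, $U=L^2\int\chi_xf$ therefore satisfies $\partial_tU\le A^\sharp(x):\nabla^2U+\frac C{L\sqrt t}U$. Since $U\to0$ as $|x|\to\infty$, the maximum principle gives the bound on $\ms_L$.
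\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:morrey}]
First let $L=1$, and let $t^*\le1$ be maximal such that \eqref{eq:boot} holds on $[0,t^*]$. Lemma \ref{lem:fisher} and \eqref{eq:coef} give $\norm a_{L^\infty}\le C/\sqrt t$ there. By \eqref{eq:weak2}, $\norm{f(t)}_{L^1_m}\le M+C\sqrt t$, and the numbers in Lemma \ref{lem:delta}(b) move by at most $C\sqrt t$. Also $\ms_1\le Ke^{C\sqrt t}$. Hence $t^*\ge\eps$, where we take $\eps$ so small that $e^{C\sqrt\eps}<2$.

Now suppose the claim holds for $2L$. On $[0,\eps L^2]$, the only condition in \eqref{eq:boot} that is not yet known is $\ms_L\le2K$. As long as it holds, Lemma \ref{lem:fisher} improves it to $\ms_L\le Ke^{C\sqrt\eps}<2K$. By continuity it holds on all of $[0,\eps L^2]$, and \eqref{eq:b} follows from the lemma.
\end{proof}

\section{Scale-Invariant \texorpdfstring{$L^\infty$}{L infinity} Regularization}\label{sec:Linfty}

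We now convert \eqref{eq:b} into a pointwise bound.

\begin{proposition}\label{prop:Linfty}
In the setting of Proposition \ref{prop:morrey}, $\norm{f(t)}_{L^\infty}\le CL^2/t^2$ for $0<t\le\eps L^2$.
\end{proposition}

The tool is a mean value inequality in which the size of $A$ enters only through the radius of the ball. It is used again in Section \ref{sec:location}.

\begin{lemma}\label{lem:mean}
Let $f$ be a solution, and let $\tau,\varrho\in(0,1]$ with $\tau<t$. Suppose that on $[t-\tau,t]\times\R^3$,
\[
f\le\lambda,\qquad A\ge c_0\nu\,\Id,\qquad|\nabla A|\le\mathsf b\sqrt\nu,
\]
where $0<c_0\le1$, and that $a\le\bar a$ on $[t-\tau,t]\times B_\varrho(x)$. Then, with $\nu_0=c_0\nu(x)/8$,
\[
f(t,x)\le\max_{|y-x|\le\varrho}\big(e^{\nu_0\tau\Delta}f(t-\tau)\big)(y)+C(c_0)\,\lambda\Big(\mathsf b\sqrt\tau+\frac{\bar a\tau}{\varrho^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $U(s,y)=\big(e^{\nu_0(t-s)\Delta}f(s)\big)(y)=\int\Gamma_s(v-y)f(s,v)\dd v$. By \eqref{eq:weak},
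\[
\partial_sU-\big(A(y)-\nu_0\Id\big):\nabla^2U=\int f\,\big[(A(v)-A(y)):\nabla^2\Gamma_s+2\nabla a\cdot\nabla\Gamma_s\big]\dd v.
\]
Let $|y-x|\le1$. Then $A(y)\ge\nu_0\Id$, and $|\nabla A|\le C\mathsf b\sqrt{\nu_0}\brak{v-y}^{3/2}$ on $[y,v]$. So the right hand side is at most $C\lambda\mathsf b(t-s)^{-1/2}$. Since $U\le\lambda$, the maximum principle on $[t-\tau,t)\times B_\varrho(x)$ gives
\[
U(s,y)\le\max_{\overline B_\varrho(x)}U(t-\tau,\cdot)+\lambda\,\frac{|y-x|^2+2\bar a(s-t+\tau)}{\varrho^2}+C\lambda\mathsf b\int_{t-\tau}^s\frac{\dd s'}{\sqrt{t-s'}}.
\]
Take $y=x$ and let $s\to t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Linfty}]
Apply Lemma \ref{lem:mean} with $\varrho=1$ and $\tau=\eta t^2/L^2$, where $\eta\le1/2$. We may take $\lambda=\sup_{[t/2,t]}\norm f_{L^\infty}$, $\mathsf b=CL/t$ and $\bar a=C/\sqrt t$. For small $\eta$, the error term is at most $\lambda/8$. The heat kernel at time $\nu_0\tau$ is bounded by $C(\nu_0\tau)^{-1/2}|z|^{-2}$. By \eqref{eq:b}, the first term is thus at most $CL^2/t^2$. The finite quantity $\Theta=\sup_{t\le\eps L^2}t^2\norm{f(t)}_{L^\infty}$ therefore satisfies $\Theta\le CL^2+\Theta/2$.
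\end{proof}

\section{Global Existence for Measure Initial Data: Proof of Proposition \ref{prop:exist}}\label{sec:exist}

We construct solutions and show that the estimates above hold for \emph{every} solution. The following statement contains Proposition \ref{prop:exist}.

\begin{proposition}\label{prop:all}
Let $f_{in}\in\Pm$ with $\norm{f_{in}}_{L^1_m}\le M$ and $\delta(f_{in})\ge\delta_0$.
\begin{itemize}
\item[(a)] A solution exists, and every solution satisfies, for $0<t\le T$,
\begin{equation}\label{eq:global}
\norm{f(t)}_{L^1_m}+\delta(f(t))^{-1}+t\norm{b[f(t)]}_{L^\infty}+t^2\norm{f(t)}_{L^\infty}\le C(m,M,\delta_0,T).
\end{equation}
\item[(b)] Let $f^n$ be solutions whose data are bounded in $L^1_m$ and converge weakly to $f_{in}$. Then a subsequence converges, in $L^1$ at every positive time, to a solution with datum $f_{in}$.
\item[(c)] If \eqref{eq:morrey} holds, there are $T_0\in(0,\frac14]$ and $C$, depending only on $m,M,\delta_0,K$, such that every solution satisfies
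\begin{equation}\label{eq:critical}
\norm{f(t)}_{L^\infty}\le C/t,\qquad f(t,B_r(x))\le C\nu(x)\,r\qquad(0<t\le T_0,\ 0<r\le1).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
We proceed in three steps.

\step{Step 1: Schwartz solutions}

Since $\ms_1\le\norm\cdot_{L^1_m}$, Propositions \ref{prop:morrey} and \ref{prop:Linfty} apply with $L_0=1$. They give \eqref{eq:global} on $(0,\eps]$. In particular the entropy is bounded at time $\eps$, hence at all later times. Lemmas \ref{lem:moments} and \ref{lem:delta}(c) then control $\norm{f(t)}_{L^1_m}$ and $\delta(f(t))^{-1}$ on $[0,T]$. We may now restart the two propositions from any time in $[0,T]$ with uniform constants. This proves \eqref{eq:global}.

\step{Step 2: Compactness}

Let $f^n$ be solutions that satisfy \eqref{eq:global} uniformly and whose data converge weakly. On compact subsets of $(0,\infty)\times\R^3$, equation \eqref{eq:landau} is uniformly parabolic with bounded coefficients. So the $f^n$ are locally uniformly H\"older continuous by the De Giorgi-Nash theorem.

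For $t$ away from $0$, the matrices $A[f^n]$ are uniformly Lipschitz in $v$. They are also uniformly H\"older in $t$: splitting the kernel at radius $r$ and using \eqref{eq:weak2} bounds their increment by $C(r^2+|t-s|r^{-3})$. Schauder estimates for $\partial_tf=A:\nabla^2f+f^2$, together with the moment bound, now give a subsequence that converges to a classical solution. The convergence is locally uniform and holds in $L^1$ at each positive time. The limit satisfies \eqref{eq:global}. It attains the limiting datum, because \eqref{eq:weak2} gives
\[
\Big|\int\varphi\,(f^n(t)-f^n_{in})\Big|\le C\sqrt t\,\norm{\nabla^2\varphi}_{L^\infty}.
\]
Approximating $f_{in}$ by $C_c^\infty$ densities and using Theorem \ref{thm:GS}, we obtain existence.

\step{Step 3: Arbitrary solutions}

Let $f$ be any solution, and put $M'=1+\sup_{s\le1}\norm{f(s)}_{L^1_m}$. For small $s>0$ we have $\delta(f(s))>\delta_0/2$. Choose $C_c^\infty$ probability densities that converge to $f(s)$ in $L^1_m$ and are bounded by some $\lambda$. Let $f^n$ be the corresponding Schwartz solutions. The maximum principle gives $f^n\le2\lambda$ up to time $1/(2\lambda)$, and Step 1 bounds $f^n$ afterwards. The limit provided by Step 2 is thus bounded on finite time intervals. By Theorem \ref{thm:Fournier} it equals $f(s+\cdot)$.

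Letting $s\to0$, we obtain \eqref{eq:global} for $f$, with $M'$ in place of $M$. In particular $\norm a_{L^\infty}$ is integrable near $t=0$. By \eqref{eq:weak2}, $\norm{f(s)}_{L^1_m}<2M$ for small $s$. Repeating the argument with $2M$ in place of $M'$ proves (a). Part (b) then follows from Step 2 and Lemma \ref{lem:delta}(b).

For (c), fix a dyadic $L_0$. By \eqref{eq:mL0} and the continuity of $\ms_L$, for small $s$ and large $n$ we have $\ms_L(f^n(0))\le C(K+1)$ for all dyadic $L\in[L_0,1]$. Thus \eqref{eq:balls} and Proposition \ref{prop:Linfty} hold for $f^n$ when $t\le\eps L^2$, with constants independent of $L_0$. We let $n\to\infty$, then $s\to0$, then $L_0\to0$. Both estimates therefore hold for $f$ and every dyadic $L$. Given $t\le T_0:=\eps/4$, take the smallest $L$ with $t\le\eps L^2$. This gives $f(t)\le C/t$, and the bound on balls for $r\ge\ell_L(x)$. For $r<\ell_L(x)$, we have $f(t,B_r(x))\le Cr^3/t\le C\nu(x)r$.
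\end{proof}

\section{Location of Critical Concentrations}\label{sec:location}

In this section and the next, $f_{in}$ satisfies \eqref{eq:morrey}, $f$ is any solution with this datum, and $t\le T_0$. Constants may depend on $m,M,\delta_0,K$. We measure the potential at scale $\rho$ by
\[
\alpha_g(\rho,x)=\int\frac{\dd g(v)}{\sqrt{\rho^2+|v-x|^2}},\qquad\alpha=\alpha_{f_{in}}.
\]
Our goal is to show that the bound $f\le C/t$ can be nearly attained only at points determined by the datum.

\begin{proposition}\label{prop:location}
For each $\eta\in(0,1)$ there are $N\ge2$ and $T_1\in(0,T_0]$ with the following property. If $t\le T_1$ and $tf(t,x)>\eta$, then
\[
\alpha(\sqrt t,x)\le N\qquad\text{and}\qquad f_{in}\big(B_{N\sqrt t}(x)\big)\ge\sqrt t/N.
\]
\end{proposition}

We begin with two consequences of \eqref{eq:critical}. Splitting at radii $r\le1$ and $1$, as in Hedberg's inequality \cite{Hedberg}, we get $b[f]\le C(r\M f+\nu/r+\brak v^{-2})$. The choice $r^2=\nu/(1+\M f)$ gives
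\begin{equation}\label{eq:hedberg}
|\nabla A|^2\le C\nu(1+\M f)\le C\nu/t.
\end{equation}
Next, let $g$ be $f_{in}$ or $f(t)$. Then $g(B_r)\le Cr$ for all balls, so the first derivatives of $\alpha_g$ in $\rho$ and $x$ are bounded by $C/\rho$. Also $\alpha_g$ is non-increasing in $\rho$. Passing through the scale $\rho+|x-y|$, we find
\begin{equation}\label{eq:log}
\alpha_g(\rho',y)\le\alpha_g(\rho,x)+C+C\log\frac{\rho+|x-y|}{\rho'}\qquad\text{for }\rho'\le\rho.
\end{equation}

\begin{lemma}\label{lem:potential}
We have $C^{-1}\big(1+\alpha(\sqrt t,x)\big)\le1+a(t,x)\le C\big(1+\alpha(\sqrt t,x)\big)$.
\end{lemma}

\begin{proof}
Since $0\le|z|^{-1}-(s+|z|^2)^{-1/2}\le\min(|z|^{-1},s|z|^{-3})$, the bounds \eqref{eq:critical} give
\begin{equation}\label{eq:aalpha}
|4\pi a(s,v)-\alpha_{f(s)}(\sqrt s,v)|\le C.
\end{equation}
Let $\rho=\sqrt t$ and $Y(s)=1+\alpha_{f(s)}(\rho,x)$ for $s\le t$. By \eqref{eq:aalpha} and \eqref{eq:log}, $a(s,v)\le CY(s)+C\log\frac{\rho+|v-x|}{\sqrt s}$. We insert this bound and $|\nabla a|\le C/\sqrt s$ into \eqref{eq:weak}, with $\varphi=(\rho^2+|v-x|^2)^{-1/2}$. Summing over dyadic shells,
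\[
|Y'(s)|\le\frac C{\rho^2}\Big(Y+\log\frac\rho{\sqrt s}\Big)+\frac C{\rho\sqrt s}\le\frac{CY}{\rho\sqrt s}.
\]
So $Y(t)$ and $Y(0)$ are comparable, and \eqref{eq:aalpha} concludes the proof.
\end{proof}

The next lemma says that a large potential disperses mass. Its proof uses $A\le\frac a2\Id$, which forces the diffusion to be strong in at least two directions. Two directions suffice, because \eqref{eq:critical} allows the mass to grow only linearly with the radius.

\begin{lemma}\label{lem:disperse}
Let $\Lambda\ge1$, $\Lambda t\le1$ and $r=\sqrt{t\nu(x)}$. If $a(s,x)\ge\Lambda\nu(x)$ for all $s\in[t/2,t]$, then
\[
f(t,B_r(x))\le C\Lambda^{-1/2}\nu(x)\,r.
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu(x)$ and $z=v-x$. Set
\[
\rho(s)^2=r^2+2\int_s^ta(s',x)\dd s',\qquad\varphi(s,v)=\rho^{-2}e^{-|z|^2/\rho^2}.
\]
There is $s_0\in[t/2,t]$ with $\rho(s_0)=\sqrt\Lambda\,r\le1$. By \eqref{eq:coef},
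\[
\partial_s\varphi+A(s,x):\nabla^2\varphi=\rho^{-4}\big(4A(s,x)z\cdot z-2a(s,x)|z|^2\big)\varphi\le0.
\]
For $s\in[s_0,t]$, we use \eqref{eq:weak} and \eqref{eq:hedberg}, and then \eqref{eq:critical} on a covering by balls of radius $\rho$. This gives
\[
\frac{\dd}{\dd s}\int f\varphi\le C\sqrt{\frac\nu t}\,\rho^{-3}\int f\,\brak z^{3/2}\brak{z/\rho}^3e^{-|z|^2/\rho^2}\le C\sqrt{\frac\nu t}\,\frac\nu{\rho^2}.
\]
Since $-(\rho^2)'\ge2\Lambda\nu$, we have $\int_{s_0}^t\nu\rho^{-2}\dd s\le\frac{\log\Lambda}{2\Lambda}$. Also $\int f\varphi\le C\nu/\rho$ at time $s_0$, and $\sqrt{\nu/t}=\nu/r$. Therefore
\[
r^{-2}f(t,B_r(x))\le C\frac\nu r\Big(\Lambda^{-1/2}+\frac{\log\Lambda}\Lambda\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:location}]
Let $\alpha_0=\alpha(\sqrt t,x)$ and $\varrho^2=t(1+\alpha_0)$. Since $\alpha_0\le t^{-1/2}$ and $t\le1/4$, we have $\varrho\le1$.

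\step{Step 1: A large value requires mass}

By Lemma \ref{lem:potential} and \eqref{eq:log}, $a\le C\varrho^2/t$ on $[t/2,t]\times B_\varrho(x)$. We apply Lemma \ref{lem:mean} with $\lambda=C/t$, $\mathsf b=C/\sqrt t$ and $\tau\le t/2$. Its error term is at most $Ct^{-1}\sqrt{\tau/t}$. Let $y$ be a point where the maximum is attained, and put $s=t-\tau$ and $r=\sqrt{s\nu(y)}$. By Chebyshev's inequality, the complement of $B_r(y)$ contributes at most $C\tau/t^2$ to the heat average. We fix $\tau/t$, depending on $\eta$, so that these two terms total at most $\eta/(2t)$. The heat kernel is then bounded by $C_\eta r^{-3}$, and so
\begin{equation}\label{eq:mass}
f(s,B_r(y))\ge c_\eta\,\nu(y)\,r.
\end{equation}

\step{Step 2: The potential is bounded}

Choose $\Lambda=\Lambda(\eta)$ so large that the conclusion of Lemma \ref{lem:disperse} at $(s,y)$ contradicts \eqref{eq:mass}. Let $T_1=\min(T_0,1/\Lambda)$. Then $a(s',y)<\Lambda\nu(y)$ for some $s'\in[s/2,s]$. The lower bound in \eqref{eq:coef} gives $|y|\le C_\eta$, and Lemma \ref{lem:potential} gives $\alpha(\sqrt t,y)\le C_\eta$. By \eqref{eq:log},
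\[
\alpha_0\le C_\eta+C\log\big(1+\sqrt{1+\alpha_0}\big).
\]
Hence $\alpha_0\le C_\eta$. It follows that $\varrho\le C_\eta\sqrt t$, and \eqref{eq:mass} gives $f(s,B_{C_\eta\sqrt t}(x))\ge c_\eta\sqrt t$.

\step{Step 3: The mass was present initially}

Let $\varphi$ be a standard cutoff, equal to $1$ on $B_{N\sqrt t/2}(x)$ and supported in $B_{N\sqrt t}(x)$. By \eqref{eq:weak2}, \eqref{eq:critical}, Lemma \ref{lem:potential} and \eqref{eq:log},
\[
\Big|\int\varphi\,(f(s)-f_{in})\Big|\le\frac C{N\sqrt t}\int_0^t\Big(C_\eta+\log\frac{N\sqrt t}{\sqrt{s'}}\Big)\dd s'\le C_\eta\frac{\log N}N\sqrt t.
\]
For large $N$, we conclude that $f_{in}(B_{N\sqrt t}(x))\ge c_\eta\sqrt t/2\ge\sqrt t/N$.
\end{proof}

\section{Uniqueness for Large Critical Data: Proof of Theorem \ref{thm:main}}\label{sec:unique}

Existence and \eqref{eq:rate} are contained in Proposition \ref{prop:all}. Stability follows from part (b) of that proposition once uniqueness is known. So let $f$ and $g$ be two solutions with datum $f_{in}$, and set
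\[
h=f-g,\qquad\bar f=\tfrac12(f+g),\qquad u=a[h],\qquad A=A[\bar f],\qquad a=a[\bar f].
\]
The estimates \eqref{eq:critical} and \eqref{eq:hedberg}, Lemma \ref{lem:potential} and the bound $A\ge c\nu\,\Id$ all hold for $\bar f$.

\step{Step 1: The equation for the difference}

By \eqref{eq:weak2} and \eqref{eq:global}, $|\hat h(t,k)|\le\min(2,C|k|^2\sqrt t)$. Splitting the integral at $|k|=t^{-1/4}$, we get
\begin{equation}\label{eq:small}
\norm{u(t)}_{L^2}^2=C\int|k|^{-4}|\hat h|^2\dd k\le Ct^{1/4}.
\end{equation}
As $-\Delta u=h$, the function $u$ is bounded in $H^2$ for $t$ away from $0$. Also $A[h]=-Ru$. Since $-\Delta a[f]=f$, equation \eqref{eq:landau} can be written as
\[
\partial_tf=\partial_i\partial_j\big(fA_{ij}[f]+2\partial_ia[f]\,\partial_ja[f]-\delta_{ij}|\nabla a[f]|^2\big).
\]
The tensor in parentheses is bounded in $L^2$ for $t$ away from $0$, so $u$ is locally Lipschitz in time with values in $L^2$. Subtracting the equation for $g$,
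\[
\partial_th=\partial_i\partial_j\big(hA_{ij}-\bar fR_{ij}u+4\partial_ia\,\partial_ju-2\delta_{ij}\nabla a\cdot\nabla u\big).
\]
By the product rule,
\begin{align*}
hA_{ij}&=-\partial_k(A_{ij}\partial_ku)+\partial_kA_{ij}\,\partial_ku,\\
\partial_j(A_{ij}\partial_ku)&=\partial_k(A_{ij}\partial_ju)+\partial_ia\,\partial_ku-\partial_kA_{ij}\,\partial_ju.
\end{align*}
Together with the symmetry of $\partial_kA_{ij}$, these give
\[
\partial_i\partial_j(hA_{ij})=-\Delta\nabla\cdot(A\nabla u)+\partial_i\partial_j\big(2\partial_kA_{ij}\,\partial_ku-\partial_ia\,\partial_ju\big).
\]
Applying $(-\Delta)^{-1}$, we arrive at
\begin{equation}\label{eq:u}
\partial_tu=\nabla\cdot(A\nabla u)+R_{ij}G_{ij},\qquad|G|\le C|\nabla A||\nabla u|+\bar f\,|Ru|.
\end{equation}

\step{Step 2: Weighted energy estimate}

Let $\omega\ge1$ be bounded and Lipschitz on $[s,s']\times\R^3$, where $0<s<s'\le T_0$. Assume that $[\omega(t)^2]\le[\brak\cdot^{-2}]$ for each $t$. We test \eqref{eq:u} with $2u\omega$ and use the Cauchy-Schwarz inequality:
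\[
\frac{\dd}{\dd t}\int u^2\omega\le\int u^2\omega\big(\partial_t\log\omega+a|\nabla\log\omega|^2\big)-\int\omega A\nabla u\cdot\nabla u+2\int|G||R(u\omega)|.
\]
By \eqref{eq:hedberg} and $A\ge c\nu\,\Id$, the last two terms are together at most
\[
C\int(1+\M\bar f)\big(|R(u\omega)|^2/\omega+|Ru|^2\omega\big).
\]
Define $\beta=(t+t\M\bar f)^{1/4}$. By \eqref{eq:critical}, $\beta\le\beta_0$ for a constant $\beta_0$. Hence $1+\M\bar f\le C\beta/t$. By Lemma \ref{lem:weights}, $\beta^2=(\M(t+t\bar f))^{1/2}$ has a universal $A_1$ bound. So $\beta\omega$ and $\beta/\omega$ are $A_2$ weights with universal bounds, and Lemma \ref{lem:weights} gives
\begin{equation}\label{eq:energy}
\frac{\dd}{\dd t}\int u^2\omega\le\int u^2\omega\Big(\partial_t\log\omega+a|\nabla\log\omega|^2+\frac{C_*\beta}t\Big).
\end{equation}
The constant $C_*$ does not depend on $\omega$.

\step{Step 3: The sets where $\beta$ is large}

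Fix $\eta\in(0,1)$ with $C_*(2\eta)^{1/4}\le1/32$. Take $N$ and $T_1\le\eta$ from Proposition \ref{prop:location}. Let $r_k=2^{-k}\sqrt{T_1}$ and
\[
\Sigma_k=\big\{x:\ \alpha(r_k,x)\le N,\ \ f_{in}(B_{Nr_k}(x))\ge r_k/N\big\}.
\]
Let $t\in[r_{k+1}^2,r_k^2]$ and suppose that $t\M\bar f(v)>\eta$. Then $t\bar f$ has average greater than $\eta$ on some ball $B_r(v)$. Since $\bar f(B_r)\le Cr$, we have $r\le C_\eta\sqrt t$. This ball contains a point where $tf>\eta$ or $tg>\eta$. By Proposition \ref{prop:location} and \eqref{eq:log}, $v\in\Sigma_k$, provided we enlarge $N$ once and for all. Thus
\begin{equation}\label{eq:good}
C_*\beta(t,v)\le\tfrac1{32}\qquad\text{for }t\in[r_{k+1}^2,r_k^2],\ v\notin\Sigma_k.
\end{equation}

The sets $\Sigma_k$ are sparse in two ways. First, let $Z_k$ be a maximal $r_k$-separated subset of $\Sigma_k$. The balls $B_{Nr_k}(x)$, $x\in Z_k$, have overlap at most $CN^3$, and each has mass at least $r_k/N$. So $Z_k$ is finite, and for $\varrho\ge1$ a ball of radius $\varrho r_k$ contains at most $C_N\varrho$ of its points. Consequently,
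\begin{equation}\label{eq:packing}
\sum_{x\in Z_k}\brak{(v-x)/r_k}^{-3/2}\le C_N\qquad\text{for all }v,
\end{equation}
where we take $C_N\ge1$.

Second, for each $\varrho\ge1$ there is $\mathcal N(\varrho)<\infty$ such that
\begin{equation}\label{eq:sparse}
\#\big\{k:\ \Sigma_k\cap\overline B_{\varrho r_k}(v)\ne\emptyset\big\}\le\mathcal N(\varrho)\qquad\text{for all }v.
\end{equation}
Indeed, $\alpha(r_k,v)$ is non-negative and non-decreasing in $k$. For each $k$ counted in \eqref{eq:sparse}, it is at most $C(N,\varrho)$ by \eqref{eq:log}. For such $k$, the ball $B_{(N+\varrho)r_k}(v)$ also has mass at least $r_k/N$, so $\alpha(r_{k+1},v)-\alpha(r_k,v)\ge c(N,\varrho)>0$.

\step{Step 4: Construction of the weight}

Let $\gamma\in(0,\frac1{32}]$ and $\Lambda\ge6$ be parameters. Define
\[
W_0=1,\qquad W_{k+1}(v)=W_k(v)+\Lambda\sum_{x\in Z_k}W_k(x)\brak{(v-x)/r_k}^{-2},
\]
and
\[
\omega(t)=\big(W_k^{1-\vartheta}\,W_{k+1}^\vartheta\big)^\gamma\qquad\text{for }t=4^{-\vartheta}r_k^2,\ 0\le\vartheta\le1.
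\]
Each $W_k$ is $1$ plus a positive combination of translates and dilates of $\brak\cdot^{-2}$. Hence $\omega$ is admissible in Step 2 on every interval $[r_n^2,T_1]$. For the same reason,
\begin{equation}\label{eq:gradW}
|\nabla\log W_k(v)|\le\max_{j<k,\ x\in Z_j}\frac2{\sqrt{r_j^2+|v-x|^2}}\le\frac1{r_k}.
\end{equation}

Let $t\in[r_{k+1}^2,r_k^2]$, $j\le k$ and $x\in Z_j$, and put $d^2=r_j^2+|v-x|^2\ge t$. By Lemma \ref{lem:potential} and \eqref{eq:log},
\[
a(t,v)\le C\big(N+\log(2d/\sqrt t)\big)\le CNd^2/t.
\]
With \eqref{eq:gradW}, this gives $a|\nabla\log\omega|^2\le CN\gamma^2/t$, whatever the value of $\Lambda$. We fix $\gamma$ so that $CN\gamma^2\le1/32$.

Next, $-t\,\partial_t\log\omega=\gamma\log_4(W_{k+1}/W_k)\ge0$. If $v\in\Sigma_k$, there is $x\in Z_k$ with $|v-x|\le r_k$. By \eqref{eq:gradW}, $W_k(x)\ge W_k(v)/3$, and so $W_{k+1}(v)\ge\Lambda W_k(v)/6$. We fix $\Lambda$ so that $\gamma\log_4(\Lambda/6)\ge C_*\beta_0$. Then \eqref{eq:energy} and \eqref{eq:good} give
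\begin{equation}\label{eq:gronwall}
\frac{\dd}{\dd t}\int u^2\omega\le\frac1{16t}\int u^2\omega\qquad\text{for almost every }t\in(0,T_1).
\end{equation}

\step{Step 5: The cost of the weight}

Unfolding the recursion, we find
\[
W_n(v)=\sum_{P\subset\{0,\dots,n-1\}}\Lambda^{|P|}\sum_{(x_k)}2^{-2\sum_{k<n}y_k},\qquad y_k=\log_2\brak{(x_{k+1}-x_k)/r_k}.
\]
The inner sum runs over the chains with $x_n=v$, $x_k\in Z_k$ for $k\in P$, and $x_k=x_{k+1}$ for $k\notin P$. Summing successively in $x_0,x_1,\dots$ and using \eqref{eq:packing}, we get
\[
\sum_{(x_k)}2^{-\frac32\sum y_k}\le C_N^{|P|}.
\]
Define $B$ by $2^B=(C_N\Lambda)^2$. By \eqref{eq:sparse} and Lemma \ref{lem:count} in the Appendix, for large $n$ every chain satisfies $B|P|-\sum y_k\le2n$. Hence
\[
W_n(v)\le2^n\sup_{P,\,(x_k)}2^{\frac12(B|P|-\sum y_k)}\le4^n.
\]
Now fix $t\in(0,T_1]$. We integrate \eqref{eq:gronwall} from $r_n^2$ to $t$ and use \eqref{eq:small}:
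\[
\norm{u(t)}_{L^2}^2\le(t/r_n^2)^{1/16}\,4^{n\gamma}\,\norm{u(r_n^2)}_{L^2}^2\le C\,4^{n(\frac1{16}+\frac1{32}-\frac14)}\longrightarrow0.
\]
So $f=g$ on $(0,T_1]$. By Theorem \ref{thm:Fournier}, $f=g$ for all times. This proves Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:super}]
For $f_{in}\in\Pm$, let $\mathsf d(f_{in})$ be the supremum of $\int_0^\infty e^{-t}\norm{f(t)-g(t)}_{L^1}\dd t$ over all pairs of solutions with this datum. Solutions exist by Proposition \ref{prop:exist}. By Theorem \ref{thm:main}, $\mathsf d(f^n_{in})\to0$ whenever $f^n_{in}$ is bounded in $L^1_m$ and converges weakly to an element of $\Pm$ satisfying \eqref{eq:morrey}.

(a) The probability densities form a complete metric subspace of $L^1_m\cap L^p$. For each $n$, the interior of $\{\mathsf d<1/n\}$ contains all $C_c^\infty$ densities, and so it is dense. The intersection of these interiors is the required $G_\delta$ set.

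(b) For each $n\ge1$ there is $\varrho_n\in(0,1)$ such that $\mathsf d(g)\le1/n$ whenever
\[
\norm g_{L^1_m}\le n,\qquad\delta(g)\ge1/n,\qquad g(B_r(x))\le nr\nu(x)\quad\text{for all }x\text{ and }\varrho_n<r\le1.
\]
Otherwise a weak limit of counterexamples would lie in $\Pm$ and satisfy \eqref{eq:morrey}, a contradiction. We may assume that $\varrho_n$ decreases to $0$. Set $\varrho_0=1$ and $\kappa=\sqrt n$ on $(\varrho_n,\varrho_{n-1}]$. A datum as in (b) satisfies the three conditions above for all large $n$, so $\mathsf d=0$.
\end{proof}

\section{Failure of the Rate \texorpdfstring{$1/t$}{1/t} for \texorpdfstring{$p<3/2$}{p<3/2}: Proof of Proposition \ref{prop:sharp}}\label{sec:sharp}

The example is a cold Maxwellian inside a warm one. Its own collisions conserve its energy, so it cannot spread itself. Fix $\gamma\in(3-3/p,\,3-2q)\subset(0,1)$. For small $r>0$, put
\[
\lambda=r^\gamma,\qquad\rho=(\lambda r^2)^{1/3},\qquad t_r=\frac{r^2}{\log(1/r)},\qquad f_{in}=(1-\lambda)\mu+\lambda r^{-3}\mu(\cdot/r).
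\]
As $r\to0$, we have $r\ll\rho\ll\lambda$, and $f_{in}\to\mu$ in $L^p\cap L^1_k$ for every $k$. Let $f$ be the solution given by Theorem \ref{thm:GS}. By convexity, the entropy of $f_{in}$ exceeds that of $\mu$ by at most $3\lambda\log(1/r)$. The entropy of $f(t)$ is at least that of $\mu$, since $\int|v|^2f\le3$. Therefore
\begin{equation}\label{eq:D}
\int_0^\infty D(f)\dd t\le3\lambda\log(1/r).
\end{equation}

Let $\Phi_0$ and $\Phi_2$ be smooth functions that are positive away from the origin, equal $1/|v|$ outside $B_3$, and equal $1$ and $|v|^2$ respectively on $B_2$. Set
\[
Y(t)=\int f\,\Phi_0(v/\rho),\qquad Z(t)=\int f\,\Phi_2(v/\rho).
\]
Then $Y(0)=\lambda(1+o(1))$ and $Z(0)\le C(\lambda r^2/\rho^2+\rho)\le C\rho$.

Let $\varphi$ be either test function, and let $\Xi=\nabla\varphi(v)-\nabla\varphi(w)$. We split the kernel as in Section \ref{sec:morrey}, now with the constant radius $\rho$. With $F=f(v)f(w)$,
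\[
2\frac{\dd}{\dd t}\int f\varphi=\iint F\,(\nabla_v-\nabla_w)\cdot(k^\sharp\Xi)-\iint k^\flat\Xi\cdot(\nabla_v-\nabla_w)F.
\]
Both integrands vanish when $v,w\in B_{2\rho}$, because $\Xi$ is then parallel to $v-w$. The first is bounded by $CF\rho^{-3}\brak{v/\rho}^{-1}\brak{w/\rho}^{-1}$, so its integral is at most $C\rho^{-3}YZ$. In the second, only pairs with $v,w\notin B_\rho$ contribute, and for them $k^\flat\Xi\cdot\Xi\le C\rho^{-3}\Phi_2(v/\rho)\Phi_2(w/\rho)$. The Cauchy-Schwarz inequality now gives
\[
|Y'|+|Z'|\le C\big(\rho^{-3}Y+\rho^{-3/2}\sqrt{D(f)}\big)Z.
\]
As long as $Y\le2\lambda$ and $t\le t_r$, the time integral of the bracket is at most $2+\sqrt3$, by \eqref{eq:D}. On that interval $Z\le C\rho$ and $|Y-Y(0)|\le C\rho=o(\lambda)$. By continuity these bounds hold up to $t_r$. At that time,
\[
\int_{B_{2\rho}}f\ge Y-CZ\ge\frac\lambda2,\qquad\int_{B_{2\rho}}|v|^2f\le\rho^2Z\le C\lambda r^2.
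\]
By Chebyshev's inequality, a ball of radius $Cr$ carries mass at least $\lambda/4$. Hence
\[
t_r^q\norm{f(t_r)}_{L^\infty}\ge c\,r^{2q+\gamma-3}\big(\log(1/r)\big)^{-q}\longrightarrow\infty\qquad\text{as }r\to0.
\]
This proves Proposition \ref{prop:sharp}.\qed

\appendix
\section{A Counting Lemma}

The following lemma says that a chain which visits the sets $\Sigma_k$ at a positive fraction of the scales must make long jumps.

\begin{lemma}\label{lem:count}
Let $r_k=2^{-k}r_0$, and let $\Sigma_k\subset\R^3$ satisfy \eqref{eq:sparse}. For every $B\ge1$ there is $n_0$ such that for all $n\ge n_0$ and all $x_0,\dots,x_n\in\R^3$,
\[
B\,\#\{k<n:x_k\in\Sigma_k\}\le2n+\sum_{k<n}y_k,\qquad y_k=\log_2\brak{(x_{k+1}-x_k)/r_k}.
\]
\end{lemma}

\begin{proof}
Set $Y_0=1$. Given $Y_i$, choose an integer $J_i>2B\,\mathcal N(2^{Y_i+2})$ and let $Y_{i+1}=Y_i+2B^2J_i$. Put $n_0=\max_{i\le6B^2}J_i$.

Suppose the inequality fails for some $n\ge n_0$. Then $P=\{k<n:x_k\in\Sigma_k\}$ has at least $2n/B$ elements, and $\sum y_k\le Bn$. The ranges $(Y_i,Y_{i+1}]$ are disjoint, so for some $i\le6B^2$,
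\[
\sum_{j:\,Y_i<y_j\le Y_{i+1}}y_j\le\frac n{6B}.
\]
Partition $\{0,\dots,n-1\}$ into at most $2n/J_i$ intervals of length at most $J_i$. We discard two kinds of indices.
\begin{itemize}
\item We discard every interval that contains some $j$ with $y_j>Y_{i+1}$. This removes at most $J_iBn/Y_{i+1}\le n/(2B)$ indices.
\item For each $j$ with $Y_i<y_j\le Y_{i+1}$, we discard the indices in $[j-2y_j,j]$. There are at most $3y_j$ of them, so this removes at most $n/(2B)$ indices in total.
\end{itemize}
At least $n/B$ elements of $P$ survive. Hence some interval $[k_0,k_1)$ of the partition contains at least $J_i/(2B)>\mathcal N(2^{Y_i+2})$ survivors. If $k$ is one of them and $k\le j<k_1$, then $y_j\le\max(Y_i,(j-k)/2)$. Therefore
\[
|x_k-x_{k_1}|\le\sum_{k\le j<k_1}2^{y_j}r_j\le2^{Y_i}r_k\sum_{j\ge k}2^{-(j-k)/2}\le2^{Y_i+2}r_k.
\]
This contradicts \eqref{eq:sparse} with $v=x_{k_1}$ and $\varrho=2^{Y_i+2}$.
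\end{proof}

\end{document}
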